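\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Res}{\mathrm{Res}}
\renewcommand{\Im}{\mathrm{Im}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Zbar}{\overline{\mathbb{Z}}}
\newcommand{\chib}{\overline{\chi}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
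\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Vs}{\mathscr{V}}
\newcommand{\ef}{\mathfrak{e}}
\newcommand{\gb}{\mathbf{g}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\tPsi}{\tilde{\Psi}}
\newcommand{\varep}{\varepsilon}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2\\ #3 & #4\end{smallmatrix}\right)}

\begin{document}
\title[Harmonic Maass Forms and Weight One Newforms]{Harmonic Maass Forms Associated to Weight One Newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary weight one newform $f$, we construct a harmonic Maass form mapping to $f$ whose holomorphic part is a first order deformation of a system of Hecke eigenvalues, up to the Petersson norm of $f$ times a series with bounded denominators. This reduces the conjecture of Duke and Li to the Petersson norm and one number for each prime, and proves it for almost all coefficients of every tetrahedral and octahedral newform. We then show that the same numbers govern the harmonic forms on every Shimura curve over $\Qb$ to which $f$ transfers, which carries the formula of Charollois and Li over to compact curves. The conjecture for the remaining coefficients of exotic forms is not settled here.
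\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

A newform $f = \sum_{n \ge 1} a(n) q^n \in S_{1, \chi}(\Gamma_0(N))$ of weight one determines a number field. By Deligne and Serre \cite{DS74}, the $a(\ell)$ are traces of Frobenius elements in an odd Artin representation $\varrho$, and the three dimensional adjoint representation $\ad\varrho$ cuts out a Galois extension $K/\Qb$. The group $\Gal(K/\Qb)$ is either dihedral or one of $A_4, S_4, A_5$. In the last three cases, $f$ is called tetrahedral, octahedral or icosahedral, or simply exotic. Stark \cite{Stark75} observed that his conjecture expresses the Petersson norm
$$
\Omega := \int_{\Gamma_0(N) \backslash \Hc} |f(\tau)|^2 \frac{du\, dv}{v}, \qquad \tau = u + iv,
$$
through logarithms of units of $K$.

This norm is the first of infinitely many transcendental invariants of $f$. Bruinier and Funke \cite{BF04} showed that $f = \xi \tf$ for a harmonic Maass form $\tf$ of weight one, where $\xi := 2iv \overline{\partial/\partial \overline{\tau}}$, and $\Omega$ can be read off from the poles of $\tf$. Let $\Ls$ be the $\Qbar$-span of the numbers $\log|\alpha|$ with $\alpha \in K^\times$. Following \cite{DL15} and the introduction of \cite{CL}, one expects that $\tf \in H_{1, \chib}(\Gamma_0(N))$ can be chosen such that all coefficients of its holomorphic part lie in $\Ls$. We call this the \textit{Duke--Li conjecture}.

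Its prototype is the incoherent Eisenstein series of Kudla, Rapoport and Yang \cite{KRY99}. Theta series of imaginary quadratic fields were treated through complex multiplication by Duke and Li \cite{DL15}, Ehlen \cite{Ehlen17} and Viazovska \cite{Via19}. For a real quadratic field, Charollois and Li \cite{CL} deformed Hecke's theta integral and obtained an explicit formula, predicted in \cite{Li16}, in which each ideal $(\lambda)$ is weighted by $\log|\lambda/\lambda'|$. All of these arguments begin by writing $f$ as a theta series of a binary quadratic form, and so apply to dihedral forms only. For the octahedral forms of level $283$, there is numerical evidence in \cite{DL15}.

Our first result is that the shape of the formula of Charollois and Li persists for \textit{every} newform. Put $b(n) := \overline{a(n)}$. Given complex numbers $\beta = (\beta_\ell)$ indexed by the primes, define $b'_\beta(n)$ by
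\begin{equation}
\label{eq:deform}
\sum_{n \ge 1} \frac{b(n) + \epsilon\, b'_\beta(n)}{n^s} = \prod_\ell \left( 1 - \frac{b(\ell) + \epsilon \beta_\ell}{\ell^{s}} + \frac{\chib(\ell)}{\ell^{2s}} \right)^{-1}, \qquad \epsilon^2 = 0,
\end{equation}
and set $b'_\beta(n) := 0$ for $n \le 0$. We write $\Zbar$ for the ring of algebraic integers.

\begin{thm}
\label{thm:Main}
Let $f \in S_{1, \chi}(\Gamma_0(N))$ be any newform. There exist complex numbers $\beta_\ell$, an integer $\kappa \ge 1$ and a harmonic Maass form $\tf \in H_{1, \chib}(\Gamma_0(N))$, with holomorphic part $\sum_{n \gg -\infty} c^+(n) q^n$ and vanishing at all cusps other than $\infty$, such that $\xi \tf = f$ and
\begin{equation}
\label{eq:Main}
c^+(n) - b'_\beta(n) \in \frac{1}{\kappa} \Zbar \cdot \Omega \qquad \text{for all } n \in \Zb.
\end{equation}
The $\beta_\ell$ are determined by $f$ modulo $\Qbar \cdot \Omega$. The Duke--Li conjecture holds for $f$ if and only if $\Omega$ and all the $\beta_\ell$ lie in $\Ls$.
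\end{thm}

\begin{cor}
\label{cor:exotic}
Suppose that $f$ is tetrahedral or octahedral. Then there are a unit $\varep$ of $K$ and an integer $\kappa' \ge 1$ such that
$$
c^+(n) \in \frac{1}{\kappa'} \Zbar \cdot \log|\varep|
$$
for all $n \le 0$, and for all but $O(x (\log x)^{-\delta} \log\log x)$ of the integers $1 \le n \le x$. Here $\delta = 1/4$ in the tetrahedral case and $\delta = 3/8$ in the octahedral case.
\end{cor}

\begin{rmk}
This falls short of the full conjecture. We do not evaluate the $\beta_\ell$ for exotic $f$, and the primes are among the indices left out in Corollary \ref{cor:exotic}. When $f$ is icosahedral, the proof gives $c^+(n) \in \Ls$ for almost all $n$ only under Stark's conjecture for $\ad\varrho$. The recent theorem of Radchenko and Wheeler \cite{RW26} on Stark units concerns abelian extensions of real quadratic fields and does not cover this case.
\end{rmk}

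\begin{rmk}
The series $\sum b'_\beta(n) q^n$ is a generalized Hecke eigenform. In this sense, $\tf$ is an archimedean counterpart of the overconvergent generalized eigenforms of Darmon, Lauder and Rotger \cite{DLR15}, for any $f$.
\end{rmk}

If the $\beta_\ell$ are logarithms of numbers in $K$, they should depend on $\varrho$ alone, and not on the modular curve or its cusps. Our second result confirms this for all newforms, including the icosahedral ones. Let $B$ be an indefinite quaternion division algebra over $\Qb$, and $M$ a common multiple of $N$ and the discriminant of $B$. The Shimura curves of $B$ are compact, so there are no Fourier coefficients, and harmonic forms have their poles in the interior. We call a meromorphic form $h$ of weight one \textit{algebraic} if the differential $2\pi i\, h(z)^2 dz$ is defined over $\Qbar$. There is a conjugate-linear involution $\Psi \mapsto \Psi^*$ preserving algebraic forms (see Section \ref{subsec:Shimura} for details).

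\begin{thm}
\label{thm:Shimura}
Let $f$ and $\beta_\ell$ be as in Theorem \ref{thm:Main}. Let $\Psi$ be an algebraic holomorphic form of weight one and level $M$ for $B$, with $T_n \Psi = a(n) \Psi$ for all $n \ge 1$ prime to $M$. Then there is a form $\tPsi$ of weight one and level $M$ such that $\xi \tPsi = \Psi$, the form $\Omega^{-1}\tPsi$ has algebraic simple poles, and
\begin{equation}
\label{eq:Shimura}
(T_\ell - b(\ell)) \tPsi = -\beta_\ell \Psi^* + \Omega \cdot h_\ell
\end{equation}
for every prime $\ell \nmid M$, where $h_\ell$ is an algebraic meromorphic form.
\end{thm}

Thus each known case of the Duke--Li conjecture yields logarithms on all Shimura curves at once. For real quadratic fields, we obtain the following. As in \cite[Theorem 1.1]{CL}, we assume class number one to keep the formula short.

\begin{cor}
\label{cor:RM}
Let $F$ be a real quadratic field of class number one with fundamental unit $\varep_F$, and let $f$ be the newform associated to a primitive ray class character $\varphi$ of $F$ ramified at exactly the first infinite place. If $\ell \nmid M$ splits as $(\lambda)(\lambda')$, then
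$$
(T_\ell - b(\ell)) \tPsi = \big( \overline{\varphi}(\lambda') - \overline{\varphi}(\lambda) \big) \log\left| \frac{\lambda}{\lambda'} \right| \cdot \Psi^* + \log \varep_F \cdot h'_\ell
$$
with $h'_\ell$ algebraic. If $\ell \nmid M$ is inert, the same holds without the first term.
\end{cor}

To prove Theorem \ref{thm:Main}, we apply $T_\ell - b(\ell)$ to $\tf$ and obtain a weakly holomorphic form. This idea is taken from \cite{BOR08} and \cite{GKO10}, where the weight is at most zero and the poles determine such a form up to a constant. In weight one they leave a cusp form undetermined, and $\beta_\ell$ measures this ambiguity. For Theorem \ref{thm:Shimura}, we lift weakly holomorphic forms to the square of a Shimura curve by the singular version, due to Borcherds \cite{Borcherds98}, of Shimizu's theta lift \cite{Shimizu72}. The main point is that the lift is algebraic, although its poles do not determine it. They do determine it after we extend it to $\SO(26, 2)$, where there are no holomorphic forms of weight one. The residue theorem then transports $\beta_\ell$ from one curve to the other.

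The paper is organized as follows. Section \ref{sec:prelim} collects facts about weight one forms and bounds their denominators. Section \ref{sec:deform} proves Theorem \ref{thm:Main} and Corollary \ref{cor:exotic}. In Section \ref{sec:lift} we show that the theta lift is algebraic, and in Section \ref{sec:tPsi} we use it to construct $\tPsi$. We close with two examples.

\section{Harmonic Maass Forms of Weight One.}
\label{sec:prelim}

We view $\Qbar$ as a subfield of $\Cb$. For a real matrix $x = \smat{a}{b}{c}{d}$ of positive determinant, put $j(x, \tau) := c\tau + d$ and
$$
(h \mid x)(\tau) := j(x, \tau)^{-1} h(x\tau).
$$
The conjugate-linear operator $\xi$ satisfies $\xi(h \mid x) = (\xi h) \mid x$.

\subsection{Principal parts and duality.}
\label{subsec:duality}
For a congruence subgroup $\Gamma \subset \SL_2(\Zb)$, denote by $S_1 \subset M_1 \subset M^!_1 \subset H_1$ the spaces of cusp forms, holomorphic forms, weakly holomorphic forms and harmonic Maass forms of weight one on $\Gamma$. A character is indicated by a second subscript. As in \cite{CL}, the definition of $H_1$ requires $\xi h$ to be a cusp form. For $h \in H_1$ and $\gamma \in \SL_2(\Zb)$, the function $h \mid \gamma$ is the sum of a holomorphic part $(h \mid \gamma)^+$ and a non-holomorphic part that decays exponentially. We write $h^+ = \sum c_h(n) q^n$. The \textit{principal part} of $h$ is the collection of all terms of exponent $\le 0$ in all the $(h \mid \gamma)^+$.

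For $g \in M^!_1$ and $h \in H_1$ with conjugate characters, Stokes' theorem evaluates the regularized Petersson product as
\begin{equation}
\label{eq:pairing}
\langle g, \xi h \rangle := \int^{\mathrm{reg}}_{\Gamma \backslash \Hc} g \, \overline{\xi h} \, \frac{du\, dv}{v} = \sum_{\gamma \in \pm\Gamma \backslash \SL_2(\Zb)} \mathrm{CT}\big( (g \mid \gamma) (h \mid \gamma)^+ \big),
\end{equation}
where $\mathrm{CT}$ is the constant term. We use two consequences of Serre duality.
\begin{itemize}
\item[(D1)] The map $\xi: H_{1, \chib} \to S_{1, \chi}$ is surjective \cite[Theorem 3.7]{BF04}.
\item[(D2)] A prescribed principal part belongs to a form in $M^!_{1, \chib}$ if and only if it pairs to zero with all of $M_{1, \chi}$ under the right hand side of \eqref{eq:pairing} \cite[Theorem 3.1]{Borcherds99}.
\end{itemize}

The space $M^!_1$ has a basis of \textit{algebraic} forms, whose expansions at all cusps have algebraic coefficients. Such a form has bounded denominators (multiply by a power of $\Delta$ and see \cite[Chapters 3 and 6]{Shimura71}). Hence a $\Qbar$-linear map $\sigma: \Cb \to \Qbar$, applied to the coefficients at all cusps, takes $g \in M^!_1$ to an algebraic form $\sigma(g)$ with the same character. In particular, the form in (D2) can be chosen algebraic if its principal part is.

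Finally, suppose that the principal part of $h$ has coefficients in a $\Qbar$-subspace of $\Cb$. Then so does that of $h \mid x$ for every $x \in \GL_2^+(\Qb)$, because $\GL_2^+(\Qb)$ is the product of $\SL_2(\Zb)$ and the upper triangular subgroup.

\subsection{Bounded denominators.}
We need a bound on denominators that is independent of the order of the poles.

\begin{lemma}
\label{lemma:denom}
Let $N \ge 3$. There is $\kappa_N \in \Nb$ such that every $g \in M^!_{1, \chib}(\Gamma_0(N))$ whose principal part has coefficients in $\Zbar$ is the sum of a form in $S_{1, \chib}(\Gamma_0(N))$ and a form with all coefficients in $\kappa_N^{-1} \Zbar$.
\end{lemma}

\begin{proof}
By averaging over $\Gamma(N) \backslash \Gamma_0(N)$, it suffices to prove the analogous statement for $\Gamma = \Gamma(N)$ and the expansions at all cusps. Let $\gamma_1, \dots, \gamma_d$ represent $\pm\Gamma \backslash \SL_2(\Zb)$. The space $M^!_1$ consists of the sections of a line bundle on the affine curve $\Gamma \backslash \Hc$, which has degree $d$ over the $j$-line. So the algebraic forms are a free $\Qbar[j]$-module of rank $d$. Choose a basis $g_1, \dots, g_d$ with coefficients in $\Zbar$ at all cusps, and form the matrix $A := (g_k \mid \gamma_i)_{i, k}$.

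If $\tau$ is not an elliptic point of $\SL_2(\Zb)$, the points $\gamma_i \tau$ of $\Gamma \backslash \Hc$ are distinct, so sections take arbitrary values there. Since $j$ is constant on these points, $\det A(\tau) \neq 0$. Now $(\det A)^2$ is a weakly holomorphic form of level one. Therefore it is a non-zero algebraic constant times a monomial in $E_4, E_6, \Delta^{\pm 1}$, and this monomial is a unit of $\Zb(\!(q)\!)$. It follows that the entries of $A^{-1}$ lie in $c^{-1} q^{-m} \Zbar[\![q^{1/N}]\!]$ for some $c, m \in \Nb$.

Write $g = \sum_k p_k(j) g_k$ with complex polynomials $p_k$, so that $(p_k(j))_k = A^{-1} (g \mid \gamma_i)_i$. For $n > m$, the coefficient of $q^{-n}$ in $p_k(j)$ involves only the principal part of $g$, and lies in $c^{-1}\Zbar$. As $j \in q^{-1} + \Zb[\![q]\!]$, descending induction shows that the coefficients of $p_k$ in degree $> m$ lie in $c^{-1}\Zbar$. After subtracting their contribution, we are left with a form $g'$ in the fixed finite dimensional space $W$ spanned by the $j^i g_k$ with $i \le m$. Its principal part $P(g')$ has coefficients in $c^{-1}\Zbar$.

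The map $P: W \to \Cb^s$ is defined over $\Qbar$. Fix a linear map $S: \Cb^s \to W$, defined over $\Qbar$, with $PSP = P$. Then $g' - SP(g')$ is a cusp form, and the denominators of $SP(g')$ are bounded independently of $g$.
\end{proof}

\subsection{Hecke operators.}
\label{subsec:Hecke}
For a prime $\ell$, the operator
$$
T_\ell h := \sum_{r \bmod \ell} h \mid \smat{1}{r}{0}{\ell} + \chib(\ell)\, h \mid \smat{\ell}{0}{0}{1}
$$
acts on $H_{1, \chib}(\Gamma_0(N))$, where $\chi(\ell) = 0$ for $\ell \mid N$. It replaces $c_h(n)$ by $c_h(\ell n) + \chib(\ell) c_h(n/\ell)$, and $\xi$ intertwines it with the operator $T_\ell$ on $S_{1, \chi}(\Gamma_0(N))$. The usual $T_n$ is a polynomial in the commuting $T_\ell$ with coefficients in $\Zbar$, and $c_{T_n h}(1) = c_h(n)$.

When $\ell \nmid N$, the matrices above preserve the set of cusps $\Gamma_0(N) \infty$ and its complement. So if the principal part of $h$ is supported at the cusp $\infty$, the same is true of $T_\ell h$. When $\ell \equiv 1 \bmod N$, the operator $T_\ell$ is given by the integral matrices of determinant $\ell$ that are congruent to $1$ modulo $N$. This set is normalized by $\SL_2(\Zb)$, so $T_\ell$ then acts on the expansion $\sum c(n) q^{n/N}$ at \textit{each} cusp by $c(n) \mapsto c(\ell n) + c(n/\ell)$.

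The form $f^* := \sum b(n) q^n$ is a newform in $S_{1, \chib}(\Gamma_0(N))$. The $T_\ell$ with $\ell \nmid N$ are simultaneously diagonalizable on $M_{1, \chib}(\Gamma_0(N))$, and the eigenspace of $f^*$ is a line. So there is a finite sum
\begin{equation}
\label{eq:e}
e = \sum_{(n, N) = 1} e_n T_n, \qquad e_n \in \Qbar,
\end{equation}
acting on this space as the Hecke equivariant projector onto $\Cb f^*$. Then $\sum \overline{e_n} T_n$ projects $M_{1, \chi}(\Gamma_0(N))$ onto $\Cb f$, with kernel orthogonal to $f$. Thus
\begin{equation}
\label{eq:functional}
\langle g, f \rangle = \Omega \sum \overline{e_n}\, c_g(n) \qquad \text{for all } g \in M_{1, \chi}(\Gamma_0(N)).
\end{equation}

\section{Deformation of Hecke Eigenvalues.}
\label{sec:deform}

By \eqref{eq:deform}, $b'_\beta(n)$ is a $\Zbar$-linear combination of the $\beta_\ell$, and
\begin{equation}
\label{eq:generalized}
(T_\ell - b(\ell)) \sum_n b'_\beta(n) q^n = \beta_\ell f^*
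\end{equation}
as formal power series.

\subsection{Construction of $\tf$.}
By (D1), there is $h \in H_{1, \chib}(\Gamma_0(N))$ with $\xi h = f$. Equations \eqref{eq:pairing} and \eqref{eq:functional} say that the principal part of $h$ and the polynomial $\Omega \sum \overline{e_n} q^{-n}$ at $\infty$ pair in the same way with $M_{1, \chi}$. By (D2), we can change $h$ by a weakly holomorphic form so that its principal part equals this polynomial.

For every prime $\ell$, the form $\Omega^{-1}(T_\ell - b(\ell)) h$ is killed by $\xi$, hence weakly holomorphic. Its principal part is algebraic, with a denominator that can be chosen independently of $\ell$. Indeed, this is clear for $\ell \nmid N$ from Section \ref{subsec:Hecke}, and only finitely many primes remain. By Lemma \ref{lemma:denom}, this form is the sum of a cusp form and a form with denominators bounded independently of $\ell$. Now apply $e$, which takes the cusp form to a multiple of $f^*$, and put
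$$
\tf := eh - c_{eh}(1) f^*.
$$
Then $\xi \tf = f$ and $c^+(1) = 0$. The principal part of $\tf$ is supported at $\infty$ and has no constant term, and its coefficients lie in $\Qbar \cdot \Omega$. Moreover, there are $\kappa \in \Nb$ and $\beta_\ell \in \Cb$ such that
\begin{equation}
\label{eq:defect}
(T_\ell - b(\ell)) \tf \equiv \beta_\ell f^* \pmod{R} \qquad \text{for all } \ell,
\end{equation}
where $R$ is the $\Zbar$-module of forms in $M^!_{1, \chib}(\Gamma_0(N))$ whose coefficients at $\infty$ lie in $\kappa^{-1} \Zbar \cdot \Omega$.

The module $R$ is stable under all $T_\ell$, and $T_\ell f^* = b(\ell) f^*$. So \eqref{eq:defect} and Taylor's formula give
$$
p(T) \tf \equiv p(b) \tf + \sum_\ell \frac{\partial p}{\partial T_\ell}(b)\, \beta_\ell f^* \pmod{R}
$$
for every polynomial $p$ in the $T_\ell$ with coefficients in $\Zbar$. For $p(T) = T_n$, this reads $T_n \tf \equiv b(n) \tf + b'_\beta(n) f^*$. Comparing coefficients of $q$ proves \eqref{eq:Main} for $n \ge 1$. After enlarging $\kappa$, it holds for $n \le 0$ as well.

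\subsection{Proof of Theorem \ref{thm:Main}.}
It remains to compare $\tf$ with other preimages of $f$.

\begin{prop}
\label{prop:unique}
Let $\Vs \subset \Cb$ be a $\Qbar$-subspace and $\alpha = (\alpha_\ell)$ a family of complex numbers. Suppose that $h \in H_{1, \chib}(\Gamma_0(N))$ satisfies $\xi h = f$ and $c_h(n) - b'_\alpha(n) \in \Vs$ for all $n \in \Zb$. Then $\Omega \in \Vs$, and $\alpha_\ell - \beta_\ell \in \Vs$ for all $\ell$.
\end{prop}

\begin{proof}
Let $\sigma: \Cb \to \Qbar$ be any $\Qbar$-linear map vanishing on $\Vs$. Choose a prime $p \equiv 1 \bmod N$. By \eqref{eq:generalized}, the weakly holomorphic form $g := (T_p - b(p)) h - \alpha_p f^*$ has coefficients in $\Vs$ at $\infty$. So $\sigma(g) = 0$, and $\sigma$ kills the coefficients of $g$ at every cusp.

Let $\sum c(n) q^{n/N}$ be the holomorphic part of $h$ at some cusp. If there were a least $n < 0$ with $\sigma(c(n)) \neq 0$, then $\sigma$ would not kill the coefficient $c(p^2 n) + c(n) - b(p) c(pn)$ of $g$. Hence $\sigma$ kills all coefficients of $h$ with negative exponent. Applying \eqref{eq:pairing} to $\langle f, \xi h \rangle$ gives $\sigma(\Omega) = 0$.

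Consequently $k := \sigma(h - \tf)$ has no poles, and lies in $M_{1, \chib}(\Gamma_0(N))$. Its coefficients are $b'_{\sigma(\alpha - \beta)}(n)$, so
$$
(T_\ell - b(\ell)) k = \sigma(\alpha_\ell - \beta_\ell) f^*
$$
by \eqref{eq:generalized}. The operator $e$ kills the left hand side and fixes the right hand side. Thus $\sigma(\alpha_\ell - \beta_\ell) = 0$. Since $\sigma$ was arbitrary, the proposition follows.
\end{proof}

Taking $\Vs = \Qbar \cdot \Omega$ gives the uniqueness of the $\beta_\ell$. Taking $\Vs = \Ls$ and $\alpha = 0$ shows that the Duke--Li conjecture implies $\Omega, \beta_\ell \in \Ls$, and the converse is clear from \eqref{eq:Main}. This completes the proof of Theorem \ref{thm:Main}.

\subsection{Proof of Corollary \ref{cor:exotic}.}
The Rankin--Selberg method gives $\Omega \in \Qbar^\times \pi^{-2} L(1, \ad\varrho)$. Complex conjugation has eigenvalues $1, -1, -1$ on $\ad\varrho$. So $L(s, \ad\varrho)$ has a simple zero at $s = 0$, and the functional equation gives $\Omega \in \Qbar^\times L'(0, \ad\varrho)$. In the tetrahedral and octahedral cases, $\ad\varrho$ acts by rotations of a cube and is defined over $\Qb$. Stark's conjecture is a theorem for rational characters (\cite{Stark75}, \cite[Chapter II]{Tate84}). Here it says that $L'(0, \ad\varrho)$ is a rational multiple of $\log|\varep|$ for a unit $\varep$ of $K$. In view of \eqref{eq:Main}, it remains to count the $n \le x$ with $b'_\beta(n) \neq 0$.

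Let $\mathcal{P}$ be the set of primes $\ell \nmid N$ with $a(\ell) = 0$. These are the $\ell \nmid N$ whose Frobenius has order two in $\Gal(K/\Qb)$. By Chebotarev's theorem, $\sum_{\ell \in \mathcal{P}, \ell \le x} 1/\ell = \delta \log\log x + O(1)$. Let $\omega(n)$ be the number of $\ell \in \mathcal{P}$ that divide $n$ exactly once. The function $b(n) + \epsilon\, b'_\beta(n)$ is multiplicative, and its value at $\ell \in \mathcal{P}$ is divisible by $\epsilon$. Therefore
\begin{equation}
\label{eq:lacunary}
\omega(n) \ge 2 \quad \Longrightarrow \quad b'_\beta(n) = 0.
\end{equation}
(This is the first order version of Serre's lacunarity argument \cite{Serre76}.) For $0 < y \le 1$, the standard upper bound for multiplicative functions with values in $[0, 1]$ \cite[Theorem 01]{HT88} gives, uniformly in $y$,
$$
y \cdot \#\{ n \le x : \omega(n) \le 1 \} \le \sum_{n \le x} y^{\omega(n)} \ll \frac{x}{\log x} \sum_{n \le x} \frac{y^{\omega(n)}}{n} \ll \frac{x}{(\log x)^{\delta(1 - y)}}.
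$$
The choice $y = 1/\log\log x$ finishes the proof.

\section{An Algebraic Theta Lift.}
\label{sec:lift}

\subsection{Weight one forms on Shimura curves.}
\label{subsec:Shimura}
Let $B$ and $M$ be as in the introduction, and $\nu$ the reduced norm. Fix an isomorphism $B \otimes \Rb \cong M_2(\Rb)$ and a maximal order $\Oc$. Write $\Oc(n)$ for the set of elements of $\Oc$ of norm $n$. It is non-empty for $n = -1$ by Eichler's theorem. Let $\Gamma \subset \Oc(1)$ be the principal congruence subgroup of level $M^3$. It is torsion free, and $X := \Gamma \backslash \Hc$ is a compact curve of genus at least two, with a model over $\Qbar$ \cite[Chapter 9]{Shimura71}. We use $z$ and $w$ as variables on $X$, put $y := \Im(z)$, and write $dA$ for the hyperbolic area. The Petersson product in weight one is $\langle h_1, h_2 \rangle := \int_X h_1 \overline{h_2}\, y\, dA$.

Weight one forms are the sections of a line bundle $\boldsymbol{\omega}$, whose square we identify with the canonical bundle by $h^2 \mapsto 2\pi i\, h^2 dz$. There is a unique $\Qbar$-structure on $\boldsymbol{\omega}$ for which this map is rational, and its rational sections are the algebraic meromorphic forms. We say that a form has \textit{algebraic simple poles} if it is locally the sum of a smooth function and an algebraic meromorphic form with at most a simple pole.

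Extend the slash operator to a right action of all of $B^\times$ by
$$
(h \mid x)(z) := j(x, z)^{-1} \overline{h(x \overline{z})} \qquad \text{if } \nu(x) < 0.
$$
A curve of genus at least two has at most one $\Qbar$-structure, and non-constant maps between such curves respect these structures. So the action of $B^\times$ preserves algebraic forms (on varying congruence subgroups).

Put $G := (\Oc/M\Oc)^\times$. A \textit{form of level $M$} is a family $\Psi = (\Psi_\mu)_{\mu \in G}$ of weight one forms on $X$ with $\Psi_{\gamma\mu} \mid \gamma = \Psi_\mu$ for all $\gamma \in \Oc(1)$. This is the classical description of an adelic form of principal level $M$. For $n$ prime to $M$, of either sign, define
\begin{equation}
\label{eq:TnB}
(T_n \Psi)_\mu := \sum_{x \in \Oc(1) \backslash \Oc(n)} \Psi_{x\mu} \mid x, \qquad \Psi^* := T_{-1} \Psi.
\end{equation}
For $n > 0$, these are the usual Hecke operators. They commute with each other and with $\xi$, are multiplicative in coprime indices, and are normal on holomorphic forms for the product $\sum_\mu \langle \Psi_\mu, \Psi'_\mu \rangle$. The map $*$ is a conjugate-linear involution, and $T_{-n} \Psi = (T_n \Psi)^*$.

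We say that a holomorphic $\Psi$ \textit{belongs to $f$} if $T_n \Psi = a(n) \Psi$ for all $n \ge 1$ prime to $M$. Then
\begin{equation}
\label{eq:Tneg}
T_{-n} \Psi = b(n) \Psi^*.
\end{equation}
By Jacquet and Langlands \cite{JL70}, non-zero forms belonging to $f$ exist for suitable $M$ if $\varrho$ is irreducible on the decomposition group at each prime ramified in $B$.

\subsection{The singular theta lift.}
Let $(V, Q)$ be a rational quadratic space of signature $(n, 2)$ with $n$ even, and bilinear form $(\,,)$. Let $L \subset V$ be an even lattice with dual $L^*$. Denote by $\Dc$ a component of the cone of $Z \in V \otimes \Cb$ with $(Z, Z) = 0$ and $(Z, \overline{Z}) < 0$. For $x \in V$, put $r = r(x, Z) := |(x, Z)|^2 / |(Z, \overline{Z})|$. The functions
\begin{equation}
\label{eq:Theta}
\Theta_\mu(\tau, Z) := v^2 \sum_{x \in L + \mu} \frac{(x, \overline{Z})}{|(Z, \overline{Z})|}\, q^{Q(x)} e^{-4\pi v r}, \qquad \mu \in L^*/L,
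\end{equation}
are the components of a form of weight $n/2 - 2$ for the Weil representation of $L$ \cite[Theorem 4.1]{Borcherds98}. Let $\gb = \sum_\mu g_\mu \ef_\mu$, with $g_\mu = \sum_m c(m, \mu) q^m$, be weakly holomorphic of weight $2 - n/2$ for the dual representation. Its lift is
$$
\Phi(Z, \gb) := \lim_{T \to \infty} \int_{\Fc_T} \sum_\mu g_\mu(\tau) \Theta_\mu(\tau, Z) \frac{du\, dv}{v^2},
$$
where $\Fc_T$ is the part $v \le T$ of the standard fundamental domain of $\SL_2(\Zb)$. The region $1 \le v \le T$ contributes
\begin{equation}
\label{eq:tail}
\frac{1}{4\pi} \sum_{0 \neq x \in L^*} c(-Q(x), x)\, \frac{e^{-4\pi r} - e^{-4\pi T r}}{(x, Z)}.
\end{equation}
On a compact subset of $\Dc$, all but finitely many terms of this sum converge uniformly as $T \to \infty$ and are dominated by a convergent series. Each of the remaining terms is $O(|(x, Z)|^{-1})$, uniformly in $T$.

\begin{prop}[{\cite[Theorem 14.3]{Borcherds98}}]
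\label{prop:Borcherds}
The function $\Phi(Z, \gb)$ is a meromorphic modular form of weight one, that is, homogeneous of degree $-1$ in $Z$, for the discriminant kernel of $L$. Near $Z_0 \in \Dc$, it differs by a holomorphic function from
$$
\frac{1}{4\pi} \sum_{0 \neq x \in L^*,\; (x, Z_0) = 0} \frac{c(-Q(x), x)}{(x, Z)}.
$$
\end{prop}

This is the case $m^+ = 1$ of the cited theorem, with the constant read off from \eqref{eq:tail}. We will apply it to $(V, Q) = (B, \nu)$ and $L = M\Oc$, so that $G \subset L^*/L$. The lines in $\Dc$ are spanned by the vectors $Z(z, w) := \smat{z}{-zw}{1}{-w}$ with $z, w \in \Hc$, and
\begin{equation}
\label{eq:Z}
(x, Z) = j(x, w)(z - xw), \qquad (Z, \overline{Z}) = -4\, \Im(z) \Im(w).
\end{equation}
Left and right multiplication by $\Gamma$ are trivial on $L^*/L$. So $\Phi(z, w, \gb) := \Phi(Z(z, w), \gb)$ is a meromorphic section of $\boldsymbol{\omega} \boxtimes \boldsymbol{\omega}$ on $X \times X$, with simple poles along Hecke correspondences.

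\subsection{Algebraicity.}
We first recall what we need about canonical models (\cite{Harris85}, \cite[Chapter III]{Milne90}; see \cite{HM20} for the orthogonal case). For $V$ of signature $(n, 2)$ with $n \ge 1$, let $Y$ be the quotient of $\Dc/\Cb^\times$ by a neat congruence subgroup of $\SO(V)$. Let $\Vc$ be the flat bundle on $Y$ attached to $V$, and $\Lc \subset \Vc$ the tautological line bundle, whose sections are the forms of weight one. Then $Y$, $\Lc$ and $\Vc$, with its connection and bilinear form, have models over $\Qbar$. If $V = V_0 \oplus W$ with $W$ positive definite, then the map $Y_0 \to Y$ and the decomposition $\Vc|_{Y_0} = \Vc_0 \oplus (W \otimes \Oc_{Y_0})$ are defined over $\Qbar$.

Take $W = \Qb x$ with $Q(x) > 0$. Then $s \mapsto (x, \nabla s)$ is an isomorphism over $\Qbar$ from $\Lc|_{Y_0}$ to the conormal bundle of $Y_0$. In other words,
\begin{equation}
\label{eq:polar}
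\text{the polar part of } (x, Z)^{-1} \text{ along } Y_0 \text{ is defined over } \Qbar.
\end{equation}

\begin{thm}
\label{thm:algebraic}
Let $L = M\Oc \subset B$, and suppose that $\gb$ has algebraic Fourier coefficients. Then the meromorphic section $\Phi(z, w, \gb)$ of $\boldsymbol{\omega} \boxtimes \boldsymbol{\omega}$ is defined over $\Qbar$.
\end{thm}

\begin{proof}
We use the embedding trick of \cite[Section 8]{Borcherds98}, which was applied to the arithmetic of Borcherds products in \cite{HM20}. Let $\Lambda$ be a positive definite even unimodular lattice of rank $24$. The form $\gb/\Delta$ has weight $-11$, and can be lifted for the lattice $L \oplus \Lambda$ of signature $(26, 2)$. Call the lift $\Phi_\Lambda$. By Proposition \ref{prop:Borcherds} and Koecher's principle, it lies in $H^0(Y_\Cb, \Lc(D))$, where $D$ is a reduced finite union of special divisors.

A non-zero holomorphic form of positive weight in signature $(26, 2)$ has weight at least $12$ \cite[Section 3]{Borcherds95}. So $H^0(Y_\Cb, \Lc) = 0$, and the map
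$$
H^0(Y_\Cb, \Lc(D)) \longrightarrow H^0(D_\Cb, \Lc(D)|_D)
$$
is injective. This map is defined over $\Qbar$, and so is the image of $4\pi \Phi_\Lambda$ by Proposition \ref{prop:Borcherds} and \eqref{eq:polar}. Hence $4\pi \Phi_\Lambda$ is defined over $\Qbar$.

Now restrict to the domain of $B$. The only vectors orthogonal to this entire domain are the $x \in \Lambda$, and for these the terms of $x$ and $-x$ in \eqref{eq:tail} cancel. So $\Phi_\Lambda$ has no pole along the domain, and its restriction is given by the theta integral. There, the theta function of $L \oplus \Lambda$ is $\theta_\Lambda \Theta_\mu$, with $\theta_\Lambda$ the theta series of $\Lambda$. It follows that $4\pi \Phi(Z, \gb\theta_\Lambda/\Delta)$ is defined over $\Qbar$ as a section of the tautological bundle $\Lc_0$ of $B$. The theta series of $E_8^3$ and of the Leech lattice differ by $720\Delta$. Taking the difference, we see that the same is true of $4\pi \Phi(Z, \gb)$.

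Finally, $Z(z, w)$ identifies the pullback of $\Lc_0$ with $\boldsymbol{\omega} \boxtimes \boldsymbol{\omega}$, after replacing $X$ by a finite cover if necessary. Two $\Qbar$-structures on a line bundle over a connected projective variety differ by a constant, which we can compute along the diagonal. For $\Lc_0$, the polar part $(z - w)^{-1}$ is rational by \eqref{eq:polar} with $x = 1$. For $\boldsymbol{\omega} \boxtimes \boldsymbol{\omega}$, the polar part $(2\pi i (z - w))^{-1}$ is rational, since its square corresponds to $dz\, dw/(z - w)^2$, whose leading coefficient is $1$ in every local coordinate. Thus $(2\pi i)^{-1} \cdot 4\pi \Phi$ is rational for $\boldsymbol{\omega} \boxtimes \boldsymbol{\omega}$, and so is $\Phi$.
\end{proof}

\section{Construction of $\tPsi$.}
\label{sec:tPsi}

In this section, $L = M\Oc$, $\iota := [\Oc(1) : \Gamma]$, and elliptic modular forms and their Petersson products are taken on $\Gamma_1 := \Gamma_1(M^3)$. The level of $L$ divides $M^3$ and $\nu$ is integral on $\Oc$, so $\Theta_\mu$ has weight $-1$ on $\Gamma_1$ for each $\mu \in G$.

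Let $f_M$ and $\tf_M$ be obtained from $f$ and $\tf$ by keeping only the Fourier terms of index prime to $M$. They are the same rational linear combination of translates of $f$ and $\tf$ by $\frac{1}{M}\Zb$. Hence they are modular on $\Gamma_1$, we have $\xi \tf_M = f_M$, and the principal part of $\tf_M$ has coefficients in $\Qbar \cdot \Omega$.

We call $g \in M^!_1(\Gamma_1)$ \textit{admissible} if it is algebraic, and its principal part is zero at the cusps other than $\infty$ and has the form $\sum t_n q^{-n}$ at $\infty$, with $n \ge 1$ prime to $M$. For such $g$, equations \eqref{eq:pairing} and \eqref{eq:Main} give
\begin{equation}
\label{eq:period}
\langle g, f_M \rangle \in \sum_n t_n b'_\beta(n) + \Qbar \cdot \Omega.
\end{equation}

\subsection{Theta integral.}
We begin with the weight one case of Shimizu's computation.

\begin{lemma}
\label{lemma:Shimizu}
If $\Psi$ belongs to $f$, then for every $\mu_0 \in G$ and $w \in \Hc$,
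$$
\sum_{\mu \in G} \int_X \Theta_\mu(\tau, Z(z, w))\, \overline{\Psi_{\mu\mu_0}(z)}\, y\, dA = \frac{\iota v}{2i}\, \overline{f_M(\tau)}\, \Psi^*_{\mu_0}(w).
$$
\end{lemma}

\begin{proof}
The group $\Gamma$ acts freely on $L + \mu$ by left multiplication. After unfolding, the orbit of $x$ contributes $v^2 q^{\nu(x)} I(x)$, where
$$
I(x) := \int_\Hc \frac{r\, e^{-4\pi v r}}{j(x, w)(z - xw)}\, \overline{h(z)}\, y\, dA, \qquad h := \Psi_{x\mu_0}.
$$
Put $n := |\nu(x)| > 0$, and let $\zeta$ be the one of $xw$, $x\overline{w}$ that lies in $\Hc$. In the coordinates
$$
\rho := \frac{z - \zeta}{z - \overline{\zeta}}, \qquad s := \frac{1}{1 - |\rho|^2} = \frac{|z - \overline{\zeta}|^2}{4 y\, \Im(\zeta)} \ge 1,
$$
we have $dA = 2\, ds\, d\arg\rho$ and $h(z) = (z - \overline{\zeta})^{-1} \sum_{k \ge 0} a_k \rho^k$ with $a_0 = 2i\, \Im(\zeta) h(\zeta)$.

If $\nu(x) > 0$, then $r = n(s - 1)$ and $z - xw = \rho (z - \overline{\zeta})$. The integrand is a function of $s$ times $\sum_k \overline{a_k}\, \overline{\rho}^k \rho^{-1}$, whose angular integral vanishes. So $I(x) = 0$.

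If $\nu(x) < 0$, then $r = ns$ and $z - xw = z - \overline{\zeta}$. Only $k = 0$ survives, and
$$
I(x) = \frac{\overline{a_0}}{j(x, w)} \cdot \frac{n}{4\, \Im(\zeta)} \int_1^\infty e^{-4\pi v n s}\, 4\pi\, ds = \frac{e^{-4\pi n v}}{2iv}\, (h \mid x)(w).
$$
Note that $q^{-n} e^{-4\pi n v} = \overline{q}^{\,n}$, and that $x \in \Oc$ reduces to an element of $G$ exactly when $n$ is prime to $M$. By \eqref{eq:TnB}, the total is therefore $\frac{\iota v}{2i} \sum_{(n, M) = 1} (T_{-n}\Psi)_{\mu_0}(w)\, \overline{q}^{\,n}$. Now use \eqref{eq:Tneg}.
\end{proof}

\subsection{A reciprocity law.}
The next result is the link between the two curves.

\begin{prop}
\label{prop:key}
Let $\tPsi$ be a form of level $M$ with algebraic simple poles, such that $\Psi := \xi\tPsi$ belongs to $f$. Let $g$ be admissible with principal part $\sum t_n q^{-n}$. Then
$$
\sum_n t_n T_n \tPsi + \langle g, f_M \rangle \Psi^*
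$$
is an algebraic meromorphic form.
\end{prop}

\begin{proof}
For $\mu \in G$, put $\gb_\mu := \frac{1}{2} \sum_{\gamma \in \Gamma_1 \backslash \SL_2(\Zb)} (g \ef_\mu) \mid \gamma$, where the slash operator includes the dual Weil representation. This form has algebraic coefficients, and its principal part is $\frac{1}{2} \sum t_n q^{-n} (\ef_\mu - \ef_{-\mu})$. Its lift is
$$
\Phi_\mu(z, w) = \int^{\mathrm{reg}}_{\Gamma_1 \backslash \Hc} g(\tau)\, \Theta_\mu(\tau, Z(z, w)) \frac{du\, dv}{v^2}.
$$
By Proposition \ref{prop:Borcherds} and \eqref{eq:Z}, the singularities of $\Phi_\mu$ are given by the terms
\begin{equation}
\label{eq:poles}
\frac{t_{\nu(x)}}{4\pi\, j(x, w)(z - xw)}, \qquad x \in L + \mu, \; \nu(x) > 0.
\end{equation}
Fix $\mu_0 \in G$. We compute $J(w) := \sum_\mu \langle \Phi_\mu(\cdot, w), \Psi_{\mu\mu_0} \rangle$ in two ways.

Since simple poles are integrable, the bound following \eqref{eq:tail} allows us to exchange the integral over $X$ with the regularized integral. Lemma \ref{lemma:Shimizu} then gives
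\begin{equation}
\label{eq:J1}
J(w) = \frac{\iota}{2i} \langle g, f_M \rangle \Psi^*_{\mu_0}(w).
\end{equation}

On the other hand, let $\phi$ be a meromorphic weight one form on $X$, and let $\xi \tilde{h} = h$. Then $d(\phi \tilde{h}\, dz) = -\phi \overline{h}\, y\, dA$ away from the poles. If the poles of $\phi$ and $\tilde{h}$ are simple and disjoint, Stokes' theorem gives $\langle \phi, h \rangle = 2\pi i \sum \Res(\phi \tilde{h}\, dz)$. For $w$ outside a discrete set, this applies to $\phi = \Phi_\mu(\cdot, w)$ and $\tilde{h} = \tPsi_{\mu\mu_0}$. Collecting the residues at the poles \eqref{eq:poles} by means of \eqref{eq:TnB}, we find
\begin{equation}
\label{eq:J2}
J(w) = \frac{i\, \iota}{2} \sum_n t_n (T_n \tPsi)_{\mu_0}(w) + \sum_{\mu} \sum_P \Res_{z = P} \big( 2\pi i\, \Phi_\mu(z, w) \tPsi_{\mu\mu_0}(z)\, dz \big),
\end{equation}
where $P$ runs over the poles of $\tPsi_{\mu\mu_0}$ on $X$.

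Each $P$ is an algebraic point, and $\{P\} \times X$ is not a polar divisor of $\Phi_\mu$. In the residue at $P$, we can replace $\tPsi_{\mu\mu_0}$ by an algebraic meromorphic form. By Theorem \ref{thm:algebraic}, the last sum in \eqref{eq:J2} is therefore an algebraic meromorphic form in $w$. Comparing \eqref{eq:J1} with \eqref{eq:J2} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Shimura}.}
Let $E$ be the space of forms belonging to $f$, and $E_{\Qbar}$ the set of its algebraic elements. Let $E^\vee_{\Qbar} \subset E$ consist of the forms whose Petersson product with every algebraic holomorphic form of level $M$ is algebraic. The $T_n$ are commuting normal operators defined over $\Qbar$, so $E$ and its orthogonal complement are defined over $\Qbar$. Hence $E_{\Qbar}$ and $E^\vee_{\Qbar}$ are both $\Qbar$-structures on $E$.

We first show that each $\Psi_0 \in E^\vee_{\Qbar}$ has a preimage $\tPsi_0$ under $\xi$ with algebraic simple poles. Averaging over $\Gamma \backslash \Oc(1)$ is the orthogonal projection from arbitrary families $(h_\mu)$ to forms of level $M$, and it is defined over $\Qbar$. So for each $\mu$, the functional $\langle \cdot, \Psi_{0, \mu} \rangle$ on $H^0(X, \boldsymbol{\omega})$ is defined over $\Qbar$. It is thus an algebraic linear combination of evaluations at algebraic points. Equivalently, it is given by $\phi \mapsto 2\pi i \sum \Res(\phi\, p\, dz)$ for a collection $p$ of algebraic simple polar parts. By Serre duality and the residue formula in the previous proof, there is a form with polar parts $p$ whose image under $\xi$ is $\Psi_{0, \mu}$. Averaging the family of these forms gives $\tPsi_0$.

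Now apply Proposition \ref{prop:key} to $\tPsi_0$ and the admissible form $g = f_M$. By \eqref{eq:period}, the positive number $\langle f_M, f_M \rangle$ lies in $\Qbar \cdot \Omega$. So $\Omega \Psi_0^*$ is algebraic, and then so is $\Omega \Psi_0$. Comparing dimensions over $\Qbar$ gives
\begin{equation}
\label{eq:structures}
\Omega \cdot E^\vee_{\Qbar} = E_{\Qbar}.
\end{equation}
From now on, we take $\Psi_0 := \Omega^{-1}\Psi$ with $\Psi$ as in the theorem.

Next, we produce an admissible form for each $\ell$. The space $M_1(\Gamma_1)$ has a basis of eigenforms for the $T_p$ with $p \nmid M$. Let $\lambda_1, \dots, \lambda_k$ be their systems of eigenvalues other than $b$. All these systems are traces of Artin representations unramified outside $M$, so each $\lambda_i$ differs from $b$ at infinitely many primes. Choose $2k$ distinct primes $p_i, p'_i \nmid M$ such that $\lambda_i$ and $b$ differ at both $p_i$ and $p'_i$. Put
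$$
\mathbf{e} := \prod_{i = 1}^k \frac{T_{p_i} - \lambda_i(p_i)}{b(p_i) - \lambda_i(p_i)},
$$
and define $\mathbf{e}'$ in the same way with the $p'_i$. We set
$$
\tPsi := \Omega \cdot \mathbf{e}\, \mathbf{e}' \tPsi_0.
$$
Since $\xi$ is conjugate-linear, $\xi(\mathbf{e}' \tPsi_0) = \Psi_0$ and $\xi\tPsi = \Psi$. The forms $\mathbf{e}' \tPsi_0$ and $\Omega^{-1}\tPsi$ have algebraic simple poles.

Let $\ell \nmid M$ be a prime. By symmetry, we may assume that it is none of the $p_i$. Expand
$$
(T_\ell - b(\ell))\, \mathbf{e} = \sum t_n T_n,
$$
a sum over squarefree $n$. If $h \in M_1(\Gamma_1)$ is an eigenform with system $\lambda$, then
$$
\sum t_n c_h(n) = c_h(1) (\lambda(\ell) - b(\ell)) \prod_i \frac{\lambda(p_i) - \lambda_i(p_i)}{b(p_i) - \lambda_i(p_i)} = 0.
$$
By (D2), there is an admissible $g$ with principal part $\sum t_n q^{-n}$. The same factorization for the multiplicative function $b + \epsilon\, b'_\beta$ gives $\sum t_n b'_\beta(n) = \beta_\ell$. So $\langle g, f_M \rangle \in \beta_\ell + \Qbar \cdot \Omega$ by \eqref{eq:period}. We apply Proposition \ref{prop:key} to $\mathbf{e}'\tPsi_0$ and $g$. As $\Omega\Psi_0^*$ is algebraic, we conclude that
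$$
h_\ell := (T_\ell - b(\ell))\, \mathbf{e}\, \mathbf{e}' \tPsi_0 + \beta_\ell \Psi_0^*
$$
is an algebraic meromorphic form. Multiplying by $\Omega$ gives \eqref{eq:Shimura}.

\begin{rmk}
Equation \eqref{eq:structures} implies that the Petersson norm of $\Psi$ lies in $\Qbar \cdot \Omega$. Period relations of this kind for the Jacquet--Langlands correspondence are well known (see e.g.\ \cite{HK91}). Theorem \ref{thm:Shimura} extends the relation from $\Omega$ to the infinitely many numbers $\beta_\ell$.
\end{rmk}

\subsection{Proof of Corollary \ref{cor:RM}.}
Put $\Vs := \Qbar \cdot \log\varep_F$. By \cite[Theorem 1.1]{CL}, there is $h \in H_{1, \chib}(\Gamma_0(N))$ with $\xi h = f$ and
$$
c_h(n) \equiv \sum_{(\lambda) \subset \Oc_F,\; \Nm((\lambda)) = n} \overline{\varphi}(\lambda) \log\left| \frac{\lambda}{\lambda'} \right| \pmod{\Vs}
$$
for all $n \in \Zb$. The function $(\lambda) \mapsto \log|\lambda/\lambda'| \in \Cb/\Vs$ is additive on ideals and vanishes on rational integers. Comparing Euler products with \eqref{eq:deform}, we obtain $c_h(n) \equiv b'_\alpha(n)$ with $\alpha_\ell := c_h(\ell)$. Proposition \ref{prop:unique} now gives $\Omega \in \Qbar^\times \log\varep_F$ and $\beta_\ell \equiv c_h(\ell) \pmod{\Vs}$. Substituting these into \eqref{eq:Shimura} proves the corollary.

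\section{Examples.}

\subsection{Level 283.}
There are two octahedral newforms of level $283$ with quadratic character \cite{Serre77}. These are the forms studied numerically in \cite{DL15}. The field $K$ is the splitting field of $X^4 - X - 1$, whose cubic resolvent field is complex. For $\ell \neq 283$, we have $a(\ell) = 0$ exactly when this polynomial has an irreducible quadratic factor modulo $\ell$.

Its value at $X = -5$ is $629 = 17 \cdot 37$, and its discriminant $-283$ is a non-residue modulo both $17$ and $37$. So the Frobenius elements at these primes are odd permutations with a fixed point, hence transpositions. By \eqref{eq:lacunary},
$$
c^+(629 m) \in \frac{1}{\kappa'} \Zbar \cdot \log|\varep|
$$
for every $m$ prime to $629$.

\subsection{Level 144.}
The newform $f = \eta(12\tau)^2 = q - 2q^{13} - q^{25} + \cdots$ is associated to a character of $F = \Qb(\sqrt{3})$, with $\varep_F = 2 + \sqrt{3}$. The last section of \cite{CL} computes coefficients of a preimage of $\eta(\tau)^2$. The one of index $11$ is congruent to
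$$
\beta_{11} = 2 \log\left| \frac{1 + 2\sqrt{3}}{1 - 2\sqrt{3}} \right| = 1.188\ldots
$$
modulo $\Qb \cdot \log\varep_F$, and the further entries illustrate \eqref{eq:deform}. Those of index $35$ and $95$ are rational multiples of $\log\varep_F$, in accordance with $a(5) = a(7) = a(19) = 0$. The one of index $275 = 25 \cdot 11$ has the value
$$
-4631291.273\ldots = -\beta_{11} - \tfrac{21099946}{6} \log\varep_F,
$$
in accordance with $b'_\beta(275) = b(25)\beta_{11}$.

Here $K = \Qb(\zeta_{12})$, and the decomposition groups at $2$ and $3$ are all of $\Gal(K/\Qb)$. So $f$ transfers to the quaternion algebra of discriminant $6$. Let $\Psi \neq 0$ be an algebraic form belonging to $f$, with $M$ a suitable power of $6$. Then Corollary \ref{cor:RM} gives
$$
T_{11} \tPsi = -2 \log\left| \frac{1 + 2\sqrt{3}}{1 - 2\sqrt{3}} \right| \cdot \Psi^* + \log(2 + \sqrt{3}) \cdot h'_{11}
$$
with $h'_{11}$ an algebraic meromorphic form on the compact Shimura curve.

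\end{document}
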